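\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\Pq}{\mathbf P}\newcommand{\Eq}{\mathbf E}
\newcommand{\Ll}{\mathcal L}\newcommand{\Kin}{\mathcal K}
\newcommand{\ve}{\varepsilon}\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Invariant measures and standing shocks for the kicked KPZ equation in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the invariant measures of the KPZ equation on $\R^d$ driven by Gaussian kicks with a nonnegative covariance of finite range. The result holds at every noise strength when $d\le2$, and throughout the very strong disorder phase when $d\ge3$. For each slope $\theta\in\R^d$ there is exactly one extremal invariant measure, and there are no others. We assume neither translation invariance nor any bound on growth at infinity. In particular, there are no $V$-shaped or conical invariant measures. The hypothesis on the disorder cannot be dropped, since such standing shocks do exist for weak noise in $d\ge3$. The proof uses neither planarity nor exact solvability. We show that the deviations of the free energy grow polynomially, deduce that polymers with a common direction merge, and then show that a standing shock would force its polymer to be impossibly straight.
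\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the steady states of KPZ growth in an arbitrary number of spatial dimensions. There are three groups of results.
\begin{enumerate}
\item The classification of all invariant measures in strong disorder (Theorem~\ref{thm:main}).
\item The absence of standing shocks in strong disorder, and their presence for weak noise (Theorem~\ref{thm:noshock} and Proposition~\ref{prop:weak}).
\item The construction and uniqueness of the solution with a given direction (Theorem~\ref{thm:Buse}).
\end{enumerate}
We begin with the history of the problem.

\subsection{Background on invariant measures in the KPZ class}
Liggett \cite{Lig} found all invariant measures of the asymmetric simple exclusion process on $\Z$. His list contains blocking measures, which are standing shocks and are not translation invariant. For the KPZ equation on the line, Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} reduced the classification to the question of whether $V$-shaped invariant measures exist, and Dunlap and Sorensen \cite{DS24} showed that they do not. Dunlap and Sorensen \cite{DS25} then proved that Brownian motions with drift exhaust the extremal invariant measures of the KPZ fixed point. That theorem is the starting point of the present paper. A half-space model was treated in \cite{DSY}. All of these proofs use the ordering of the line and explicit invariant measures.

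For non-integrable forced Burgers equations on the line, there is a unique stationary solution with each mean velocity \cite{BCK,BL,DGR}. The kicked viscous model of Bakhtin and Li \cite{BL} is the one we study, in general dimension. Bakhtin and Khanin \cite{BK} conjectured that this uniqueness persists on $\R^d$. Dunlap \cite{Dun} constructed spacetime-stationary solutions for white-in-time forcing in $d\le3$, and uniqueness results are available for weak noise in $d\ge3$ \cite{Kif,HKN}. We know of no published uniqueness or classification theorem for $d\ge2$ in strong disorder, a regime that contains every noise strength in $d=2$.

\subsection{Preliminaries and notation}
Let $(V_k)_{k\in\Z}$ be independent, centered, stationary Gaussian fields on $\R^d$. Their common covariance $R$ is assumed to be H\"older continuous, nonnegative, not identically zero, and supported in a ball of radius $r_0$. We consider
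\[
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\sum_kV_k(x)\,\delta(t+k+\tfrac12).
\]
Any positive viscosity can be brought to this form by scaling. The index $k$ runs into the past, so that polymers run forward. With $p_t$ the heat kernel, $h(\cdot,-k)=T_kh(\cdot,-k-1)$, where
\[
T_kf(x)=\log\int Z(k,x;k+1,y)e^{f(y)}\,dy,\qquad
Z(k,x;m,y)=p_{m-k}(y-x)\,E\exp\sum_{j=k}^{m-1}V_j(X_{j+1/2}).
\]
Here $X$ is a Brownian bridge from $(k,x)$ to $(m,y)$. Its law, reweighted by the exponential, is the \emph{polymer} between these points.

Let $\pi[f]=f-f(0)$. A law $\mu$ on continuous functions vanishing at $0$ is \emph{invariant} if, for $f\sim\mu$ independent of $V_0$, the function $T_0f$ is a.s.\ finite and $\pi[T_0f]\sim\mu$. A \emph{solution} is a sequence with $u_k=\pi[T_ku_{k+1}]$. Its polymer from $(k,x)$ is the process whose law up to each integer time $n$ is that of Brownian motion reweighted by $\exp(\sum_{j=k}^{n-1}V_j(X_{j+1/2})+u_n(X_n))$. By Kolmogorov's extension theorem, an invariant $\mu$ gives a \emph{stationary solution} $(V_k,u_k)_{k\in\Z}$, in which $u_k\sim\mu$ is independent of $(V_j)_{j<k}$. This sequence is ergodic if $\mu$ is extremal.

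Jensen's inequality makes $\E\log\int Z(0,0;n,y)\,dy$ superadditive. Let $\lambda\le R(0)/2$ be its linear growth rate. Our strong disorder hypothesis is
\begin{equation}\label{SD}
d\le2\qquad\text{or}\qquad\lambda<R(0)/2.\tag{SD}
\end{equation}
The second condition is usually called very strong disorder. In any dimension it holds once the kicks are multiplied by a large constant.

\subsection{Characterization of the invariant measures}
\begin{theorem}\label{thm:main}
Assume \eqref{SD}. For each $\theta\in\R^d$ there is an invariant measure $\mu_\theta$ under which $f$ has stationary increments and $f(x)=\theta\cdot x+o(|x|)$ almost surely. The extremal invariant measures are exactly the measures $\mu_\theta$, $\theta\in\R^d$.
\end{theorem}

Thus every invariant measure is a mixture of the $\mu_\theta$, and the translation symmetry of the equation is never broken. The outline of the proof is that of \cite{DS25}. We attach asymptotic directions to a stationary solution, show that one direction determines the solution, and exclude the coexistence of several directions. Each step needs a different argument here. Paths in $\R^d$ need not cross, a solution could carry a continuum of directions, and there is no formula for $\mu_\theta$.

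\subsection{Standing shocks}
The following theorem is the step that passes from uniqueness to classification.

\begin{theorem}\label{thm:noshock}
Assume \eqref{SD}. For every ergodic stationary solution there is a deterministic $\theta\in\R^d$ such that, almost surely, its polymer from any point satisfies $X_t/t\to\theta$ with probability one.
\end{theorem}

This is false for weak noise, where the solution of each slope is given by a convergent martingale.

\begin{proposition}\label{prop:weak}
Let $d\ge3$ and multiply the kicks by a sufficiently small constant. For every $\theta\ne0$ there is an invariant measure under which $f(t\theta)/|t|\to|\theta|^2$ in probability as $t\to\pm\infty$.
\end{proposition}

In \cite{DS24,DS25}, shocks are shown to wander by computing with explicit jointly invariant measures. We argue as follows instead. A standing shock balances two conditionally independent free energies, so each is concentrated on a bounded scale. Shear invariance then forces the polymer to be nearly straight. But straight paths lose so much free energy that no choice of endpoints can favor them.

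\subsection{One solution for each direction}
\begin{theorem}\label{thm:Buse}
Assume \eqref{SD} and fix $\theta\in\R^d$. Almost surely, the limit
\[
W^\theta(x)=\lim_{N\to\infty,\ z/N\to\theta}\log\frac{Z(0,x;N,z)}{Z(0,0;N,z)}
\]
exists for every $x$, and $W^\theta(x)=\theta\cdot x+o(|x|)$. The law $\mu_\theta$ of $W^\theta$ is invariant.
\end{theorem}

Theorems~\ref{thm:noshock} and~\ref{thm:Buse} both rest on a polynomial lower bound for the deviations of the free energy, Proposition~\ref{prop:growth}. Several ideas are borrowed. We use shear invariance as in \cite{BCK,BL}, the fractional moment bound of Comets and Vargas \cite{CV}, and Newman's dyadic straightness argument \cite{New}. Lemma~\ref{lem:insert} adapts the idea, due to Junk \cite{Junk} and Junk and Lacoin \cite{JL}, that the many possible positions of a rare favorable region produce the threshold $1+2/d$. Our use of Kahane's inequality parallels the use of the BK inequality for disjoint geodesics in \cite{BHS}.

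\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains estimates valid at every noise strength. Section~\ref{sec:growth} proves the polynomial lower bound. Theorem~\ref{thm:Buse} is proved in Section~\ref{sec:Buse}, and Theorems~\ref{thm:noshock} and~\ref{thm:main} in Section~\ref{sec:class}. Appendix~\ref{app:Gauss} states the Gaussian inequalities we use, and Appendix~\ref{app:weak} proves Proposition~\ref{prop:weak}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and conventions}
Constants $c,C$ depend only on $d$ and $R$, and $C_V$ denotes an a.s.\ finite function of the kicks. We write $\Pq,\Eq$ for a polymer measure given the kicks, and $\Pp,\E$ for the joint law of everything. The norm $\|Y\|=\inf\{a:\E e^{|Y|/a}\le2\}$ measures exponential tails. Taking a maximum of $N$ variables multiplies it by at most $C\log(2N)$.

Paths are indexed by $\frac12\Z$. Put $\langle v,X\rangle=2\sum_t(v_{t+1/2}-v_t)\cdot(X_{t+1/2}-X_t)$ and $\Kin(X)=\frac12\langle X,X\rangle$, so that Brownian motion has density proportional to $e^{-\Kin}$. Define
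\[
\Ll(k,x;m,y)=\log Z(k,x;m,y)-\lambda(m-k),\qquad F(k,x;m,y)=\Ll(k,x;m,y)-\log p_{m-k}(y-x),
\]
and let $F_n=F(0,0;n,0)$ and $U_n=\log\int e^{\Ll(0,0;n,y)}dy$. The basic scales are
\[
b(n)=1\vee\max_{m\le n}\E F_m^-,\qquad b^*(2^J)=\sum_{j=0}^J(1+j)\,b(2^{J-j}),\qquad\phi_n(s)=s^{-1}\log\E e^{sF_n}.
\]
We call $m$ a \emph{record} if $\E F_m^-=b(m)$. A \emph{dyadic} number is one of $1,2,4,\dots$.

\subsection{Semiconvexity and shear invariance}
The function $\Ll(k,x;m,y)+|x|^2+|y|^2$ is a log-Laplace transform, so it is convex in $(x,y)$. Its value at the center of a cube is therefore at most its average over the cube. We call this \emph{semiconvexity}. It gives
\begin{equation}\label{tri}
\Ll(k,x;m,y)\ge\Ll(k,x;j,z)+\Ll(j,z;m,y)-C\qquad(k<j<m)
\end{equation}
and $\Ll(0,0;n,y)\le U_n+C$. By \eqref{tri}, the density of a polymer at an intermediate integer time is at most $C$.

For a deterministic path $v$, the kicks $V^v_j=V_j(v_{j+1/2}+\cdot)$ have the same law as $V$. So the law of the field $F$ is unchanged when an affine function of time is added to all positions. In particular, $F(k,x;m,y)$ has the law of $F_{m-k}$. Next, let $G$ be the log partition function of a polymer on $[0,n]$ with any given weight on its endpoint, and let $G^v$ be the same quantity for $V^v$. If $v_0=v_n=0$, translating the path by $v$ gives
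\begin{equation}\label{shear}
\Eq e^{\langle v,X\rangle}=\exp\bigl(\Kin(v)+G^v-G\bigr).
\end{equation}

Jensen's inequality shows that $U_n$ dominates an average of copies of $F_n$. It also shows that $F_{m+n}$ dominates an average of sums of independent copies of $F_m$ and $F_n$. Hence
\[
\E F_n\le\E U_n\le0,\qquad \E U_n^-\le b(n),\qquad b(m+n)\le b(m)+b(n).
\]
In the same way, $\log\E e^{sF_n}$ is superadditive for $0<s\le1$.

For the polymer from $(0,0)$ to $(n,0)$ we also have
\begin{equation}\label{moments}
\E\,\Kin(X)\le Cn,\qquad \E\bigl|X_m-X_k-\Eq(X_m-X_k)\bigr|^2\le d(m-k).
\end{equation}
The first bound follows from $\E\log\Eq e^{\Kin/2}\le Cn$, which is Jensen's inequality applied to the numerator and the denominator. The second follows by expanding $\E\log\Eq e^{\tau\langle v,X\rangle}=\tau^2\Kin(v)$ to second order and using Fatou's lemma.

\subsection{An interpolation inequality}
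Let $X$ be the polymer from $(0,0)$ to $(L,0)$. Put $S_m=\Ll(0,0;m,X_m)$, and let $q_m$ be the $\Pq$-density of $X_m$, evaluated at $X_m$.

\begin{lemma}\label{lem:PL}
Let $0<w<1$ and $a\ge0$.

\textup{(i)} For $Y\in\{F_L,U_L\}$ and $y,y'\in\R$,
\[
\Pp\bigl(Y\ge(1-w)y+wy'-a\bigr)+e^{-a}\ge\Pp(Y\ge y)^{1-w}\,\Pp(Y\ge y')^w.
\]

\textup{(ii)} Let $\mathcal T\subset\{1,\dots,L-1\}$ and let $A,A',E\subset\R^{\mathcal T}$ be Borel. Suppose that $E$ contains every $\sigma$ for which there is $\alpha\in(1-w)A+wA'$ with $\sigma_m-\sigma_k\ge\alpha_m-\alpha_k-2a-C$ for all $k<m$ in $\mathcal T$. Then
\[
\Pp(S\in E)+e^{-a}+\sum_{m\in\mathcal T}\Pp(q_m<e^{-a})\ge\Pp(S\in A)^{1-w}\,\Pp(S\in A')^w.
\]
\end{lemma}
\begin{proof}
Let $\eta=V^X$ be the kicks seen from the path, and let $\zeta=(X,\eta)$. Writing a competing path as $X+\xi$ gives
\[
\log Z(k,X_k;m,X_m)=\Gamma_{k,m}(\zeta)-\Kin(X|_{[k,m]}),\qquad
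\Gamma_{k,m}(\zeta)=\log\int e^{\sum_j\eta_j(\xi_{j+1/2})-\Kin(\xi)-\langle X,\xi\rangle}\,d\xi.
\]
Here $\xi$ vanishes at $k$ and $m$, and $d\xi$ includes the Gaussian normalization. Each $\Gamma_{k,m}$ is convex in $\zeta$. By shear invariance, $\zeta$ has density $\varrho=\exp(\sum_j\eta_j(0)-\Gamma_{0,L})$ with respect to the product of $dX$ and the Gaussian law of the kicks.

Given $\zeta,\zeta'$, set $\zeta_w=(1-w)\zeta+w\zeta'$ and
\[
\delta_{k,m}=(1-w)\Gamma_{k,m}(\zeta)+w\Gamma_{k,m}(\zeta')-\Gamma_{k,m}(\zeta_w)\ge0.
\]
Then $\varrho(\zeta_w)=e^{\delta_{0,L}}\varrho(\zeta)^{1-w}\varrho(\zeta')^w$. Suppose that $\delta_{0,L}\le a$ and that $q_m(\zeta_w)\ge e^{-a}$ for all $m\in\mathcal T$. Since $\log q_m=\Gamma_{0,m}+\Gamma_{m,L}-\Gamma_{0,L}\le C$, we get $\delta_{0,m}\le2a+C$. Now
\[
S_m-S_k=\Gamma_{0,m}-\Gamma_{0,k}-\Kin(X|_{[k,m]})-\lambda(m-k),
\]
and every term but the first is concave. So $S(\zeta)\in A$ and $S(\zeta')\in A'$ imply $S(\zeta_w)\in E$. Therefore (G1) of Appendix~\ref{app:Gauss} applies to the three functions
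\[
\mathbf 1_{S\in A}\,\varrho,\qquad\mathbf 1_{S\in A'}\,\varrho,\qquad\Bigl(\mathbf 1_{S\in E}+e^{-a}+\sum_m\mathbf 1_{q_m<e^{-a}}\Bigr)\varrho,
\]
which proves (ii). For (i), use the same argument with $F_L=\Gamma_{0,L}-\Kin(X)+\text{const}$. No condition on $q_m$ is needed. For $U_L$, leave the right endpoints of $X$ and $\xi$ free.
\end{proof}

\begin{lemma}\label{lem:tails}
We have $\|F_L\|+\|U_L\|\le Cb(L)$, and $\bigl\||X_t|\bigr\|\le C\sqrt{Lb(L)}$ for all $t$.
\end{lemma}
\begin{proof}
Let $b=b(L)$ and $Y\in\{F_L,U_L\}$, so that $\E Y^\pm\le b$. For $u>15$, apply Lemma~\ref{lem:PL}(i) with $y=-2b$, $y'=ub$, $w=15/u$ and $a=3$. This gives
\[
\tfrac12\Pp(Y\ge ub)^{15/u}\le\Pp(Y\ge10b)+e^{-3}\le0.15.
\]
The lower tail is bounded in the same way by (G1), because $Y$ is convex in $V$. For the last claim, apply \eqref{shear} and Markov's inequality with $\langle v,X\rangle$ equal to $\pm\sqrt{b/L}$ times a coordinate of $X_t$. This $v$ has $\Kin(v)\le b$.
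\end{proof}

\begin{lemma}\label{lem:extract}
Fix $\ve\in(0,1/100)$. Suppose $\log\E e^{sF_L}\ge\Lambda$, where $\Lambda$ is large depending on $\ve$.

\textup{(i)} There is $y_1\ge\Lambda/(2s)$ with $\Pp(F_L\ge y_1)\ge e^{-(1+\ve)sy_1}$.

\textup{(ii)} If $s\le\ve$ and $(b(L)+1/s)/\ve\le y\le\Lambda/(4s)$, then $\Pp(F_L\ge y)\ge e^{-(1+30\ve)sy}$.
\end{lemma}
\begin{proof}
If (i) failed, integrating the tail would give $\E e^{sF_L}\le e^{\Lambda/2}+1/\ve$. For (ii), let $\tilde y=(1+20\ve)y$. Interpolate between the levels $-2b(L)$ and $y_1$ in Lemma~\ref{lem:PL}(i), with $w=\tilde y/y_1$ and $a=(1+\ve)s\tilde y+2$. Since $\tilde y-2b(L)-a\ge y$, we get $\Pp(F_L\ge y)\ge\frac14e^{-(1+\ve)s\tilde y}$. Finally, use $sy\ge1/\ve$.
\end{proof}

\subsection{Chaining and fractional moments}
For $\rho\ge1$ let $Q=[-\rho,\rho]^d$ and $F_m^\square=\sup_{x,y\in Q}F(0,x;m,y)$.

\begin{lemma}\label{lem:chain}
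Let $n$ be dyadic, $m\ge n$, and $\mathcal E=\rho^2/n+b^*(n)+\log m$.

\textup{(i)} We have $F_m^\square\le F'+G$, where $F'$ is a copy of $F_{m+2n}$, $G$ is independent of $F_m^\square$, and $\|G\|\le C\mathcal E$.

\textup{(ii)} If $m\ge3n$, then $\bigl\|\sup_{x,y\in Q}|F(0,x;m,y)|\bigr\|\le C(b(m)+\mathcal E)$.
\end{lemma}
\begin{proof}
We first show that $\|\sup_{x\in Q}\Ll(0,x;n,0)^-\|\le C(\rho^2/n+b^*(n))$. Write $n=2^J$. Let $x_j$ be a nearest point to $x$ in $2^{1-j}\rho\Z^d$, with $x_0=0$. Apply \eqref{tri} along the points $(2^{J-j},x_j)$ for $j=J,\dots,0$.

The link from $x_j$ to $x_{j-1}$ lasts a time $2^{J-j}$ and has at most $C2^{dj}$ possible pairs of endpoints. By Lemma~\ref{lem:tails}, the maximum of $|F|$ over these pairs has norm at most $C(1+j)b(2^{J-j})$. The heat kernels cost at most $C(\rho^2/n+J^2)$ in total, and $J^2\le2b^*(n)$. The remaining link, from $(0,x)$ to $(1,x_J)$, is bounded below by Jensen's inequality. It costs $C(1+\rho^2/n)$ plus $\sup_{2Q}|p_{1/4}*V_0|$, and this supremum has norm at most $C\log(2+\rho)\le C(1+J+\rho^2/n)$. This proves the bound.

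The same bound holds with time reversed. For (i), join $Q$ to $(-n,0)$ and to $(m+n,0)$. For the lower bound in (ii), go through $(n,0)$ and $(m-n,0)$. The upper bound in (ii) follows from (i).
\end{proof}

\begin{lemma}\label{lem:frac}
\textup{(i)} We have $b(m)\le C\sqrt m\log(2m)$.

\textup{(ii)} There are $c_1,C_1>0$ with the following property. Let $m$ be a record and $b=b(m)$. Let $n\le m/3$ be dyadic with $b^*(n)+\log m\le c_1b$, and put $s_1=C_1\log(m/n)/b$. Then $\phi_m(s)\ge sb/(8s_1)$ for all $s\ge s_1$.
\end{lemma}
\begin{proof}
Let $m'=m-2n$ and $0<s\le1$. Partition $\R^d$ into translates of $Q$, and split $e^{U_{km'}}$ according to the cubes visited at the multiples of $m'$. The inequality $(\sum a_i)^s\le\sum a_i^s$ and the Gaussian tail bound give
\[
e^{s\E U_{km'}}\le\E e^{sU_{km'}}\le\Bigl[C\bigl(1+m/(s\rho^2)\bigr)^{d/2}\,\E e^{sF^\square_{m'}}\Bigr]^k.
\]
Since $\E U_{km'}=o(k)$, the bracket is at least $1$. Lemma~\ref{lem:chain}(i) and Jensen's inequality then yield
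\begin{equation}\label{CV}
\phi_m(s)\ge-Cs^{-1}\log\bigl(2+m/(s\rho^2)\bigr)-C\mathcal E.
\end{equation}
For (i), take $n=\rho=1$ and $s=m^{-1/2}$, and use (G2).

For (ii), take $\rho^2=c'nb$. Choose $c'$ small, then $C_1$ large, then $c_1$ small. With these choices $s_1\le1$, and \eqref{CV} gives $\phi_m(s_1/2)\ge-b/16$. By (G3), $\phi_m$ is convex, with $\phi_m(0)=\E F_m\le0$. If $\E F_m\le-b/2$, convexity gives $\phi_m(s_1)\ge b/8$. Otherwise $\E F_m^+\ge b/2$. Then $\Pp(F_m\ge b/4)\ge c$ by Lemma~\ref{lem:tails}, and again $\phi_m(s_1)\ge b/8$. Convexity extends the bound to $s\ge s_1$.
\end{proof}

\section{Polynomial growth of the deviations}\label{sec:growth}
From now until the appendices we assume \eqref{SD}. Think of a bound $\Pp(F_L\ge y)\ge e^{-sy}$ as saying that free energy can be gained at the price $s$. We first show that the price tends to $0$ slowly. We then use Lemma~\ref{lem:PL} to turn this into polynomial growth of $b$.

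\subsection{Lowering the price}
Call $(L,s)$ \emph{admissible} if $\log\E e^{sF_L}\ge\sqrt L$.

\begin{lemma}\label{lem:insert}
Fix $s_0\in(1,1+2/d)$. There are $c_0,C_0>0$ with the following property. Suppose that $L\ge C_0$, $0<s\le s_0$, $sy\ge C_0\log L$ and $\Pp(F_L\ge y)\ge e^{-sy}$. Then $(n,(1-c_0)s)$ is admissible for some $n\in[L^2,e^{sy}]$.
\end{lemma}
\begin{proof}
Let $\delta=1-(s_0-1)d/2>0$. Let $\kappa$ be small, $N=\lceil e^{\kappa sy}\rceil$ and $M=N^2$. Take $C_0$ so large that $\log L\le\kappa\log N$. The constants $C$ below do not depend on $\kappa$.

By (G2), $sy\le CL$. Bridges leaving $[-L^2,L^2]^d$ contribute at most $e^{CL-cL^3}$ to $\E e^{F_L}$. So there is an event $\mathsf B$ of probability exactly $p=e^{-sy}/2$, determined by $V_0,\dots,V_{L-1}$ in this box, on which $\Ll(0,0;L,0)\ge y-C\log L$.

\emph{Insertion.} Sample the polymer $X$ from $(0,0)$ to $(3NM,0)$. For $1\le i\le M$, choose $k_i$ independently and uniformly among the $N$ integers in the middle third of $[3N(i-1),3Ni)$. Let $z_i\in\Z^d$ be nearest to $X_{k_i}$, and let $z_0=0$. At each time $k_i$ insert $L$ new kicks, conditioned on the translate of $\mathsf B$ by $z_i$. This gives a sequence $V'$ of $n=M(3N+L)$ kicks.

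Write $\Ent$ for Shannon entropy. The entropy of a lattice vector with variance $\sigma^2$ is at most $\frac d2\log(1+\sigma^2)+C$. So \eqref{moments} gives
\[
H_1:=\Ent(z\mid V,k)\le M(\tfrac d2\log N+C),\qquad\sum_i\E|z_i-z_{i-1}|^2\le CMN^2,\qquad\Ent(z\mid k)\le CM\log N.
\]
The insertion replaces the heat kernel between the kick times $k_i\pm\frac12$ by a passage through the new block. By semiconvexity, the logarithm of its weight, less $\lambda L$, is at least $y-C\log L-C\sum_\pm|X_{k_i\pm1/2}-z_i|^2$. Restrict the old polymer to the cubes $z_i$, which costs $H_1$ on average. Jensen's inequality and \eqref{moments} then give
\begin{equation}\label{gain}
\E F_n(V')\ge M(y-C\log L)-H_1-b(3NM).
\end{equation}
Let $H_2=\Ent(k,z\mid V')$. The triple $(V',k,z)$ has density $N^{-M}p^{-M}\Pq(z)$ on its support, with respect to the law of $V$ times counting measure. So the relative entropy of $V'$ with respect to the law of $V$ is
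\begin{equation}\label{cost}
M\log(1/p)-M\log N-H_1+H_2.
\end{equation}

\emph{Locating the blocks.} We claim that $H_2\le C\kappa M\log N$. The $i$th \emph{search region} consists of the $N$ possible starting times of block $i$, together with the lattice points within $N^2$ of $z_{i-1}$. Call $i$ \emph{clean} if the inserted block lies in this region, and every translate of $\mathsf B$ occurring there in $V'$ is within $L$ in time and $3L^2$ in each coordinate of it.

Let $V''$ be obtained by inserting unconditioned blocks instead. Since $R$ has finite range, we can make $V''$ agree with $V'$ except within distance $r_0$ of the conditioned boxes. If $i$ is not clean, then either $|z_i-z_{i-1}|>N^2$ or the search region contains an occurrence of $\mathsf B$ in $V''$. Let $Y$ count the indices of the second kind. For deterministic $(k,z)$ these events are independent, and each has probability at most $CN^{2d+1}p\le\sqrt p$. Thus $\E p^{-Y/2}\le2^M$ for deterministic $(k,z)$. For the random $(k,z)$, the entropy inequality gives
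\[
\tfrac12\log(1/p)\,\E Y\le\Ent(z\mid k)+M\log2.
\]
Hence at most $C\kappa M$ indices are unclean on average.

Given $V'$ and $z_{i-1}$, a clean pair $(k_i,z_i)$ has at most $CL^{2d+1}$ possible values. An unclean pair can be encoded with length $\log N+C\log(2+|z_i-z_{i-1}|)$. Adding one bit for the type and summing over $i$ proves the claim.

\emph{Conclusion.} Let $s'=(1-c_0)s$. The entropy inequality bounds $\log\E e^{s'F_n}$ below by $s'$ times \eqref{gain}, minus \eqref{cost}. Lemma~\ref{lem:frac}(i) gives $b(3NM)\le CM$, so
\[
M^{-1}\log\E e^{s'F_n}\ge-c_0sy+(\delta-C\kappa)\log N-C.
\]
Choose $\kappa$ with $C\kappa\le\delta/2$, and put $c_0=\delta\kappa/4$. For large $C_0$ the right side is at least $1$. Since $M\ge\sqrt n$, we are done.
\end{proof}

\begin{lemma}\label{lem:price}
There is $\gamma\in(0,1/10)$ such that $(L,(\log L)^{-\gamma})$ is admissible for arbitrarily large $L$.
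\end{lemma}
\begin{proof}
We first find $s<1+2/d$ for which $\E e^{sF_L}$ grows exponentially. If $\lambda<R(0)/2$, take $s=1$. Now suppose $d\le2$. Then $\E e^{2F_L}\ge E\exp\sum_jR(\sqrt2X_{j+1/2})$ for a Brownian bridge $X$. Let $P$ be convolution with $p_2$. By recurrence, there is $g\in L^2$, equal to $1$ on the support of $R$, with $\int g(g-Pg)<\int(1-e^{-R})$. Testing on $e^{-R/2}g$ shows that $e^{R/2}Pe^{R/2}$ has norm greater than $1$. This operator is a compact perturbation of $P$, so its norm is an eigenvalue with a positive eigenfunction. Thus $\E e^{2F_L}$ grows exponentially. Since $\log\E e^{3F_L}\le CL$, H\"older's inequality gives the same for some $s<2$.

Fix $s_0\in(s\vee1,1+2/d)$, and fix $\ve$ much smaller than $c_0$ and $s_0-s$. Lemmas~\ref{lem:extract}(i) and~\ref{lem:insert} reduce $s$ by the factor $1-c_0/2$. After finitely many such steps we have an admissible $(L,s)$ with $s\le\ve$ and $L$ large. We claim that $(L',(1-c_0/2)s)$ is then admissible for some $L'\in[L^2,L^C]$. Iterating the claim proves the lemma.

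Let $A$ be a large constant. If $b(L)\le A\log L/s$, apply Lemma~\ref{lem:extract}(ii) with $y=A'\log L/s$, for a larger constant $A'$, and then Lemma~\ref{lem:insert}. Otherwise, take a record $m\le L$ with $b(m)=b(L)$. Lemma~\ref{lem:frac}(ii) with $n=1$ gives $\log\E e^{sF_m/2}\ge1$. By superadditivity, $(mL^2,s/2)$ is admissible. Admissibility is preserved when $s$ increases, so the claim follows.
\end{proof}

\subsection{The doubling estimate}
\begin{proposition}\label{prop:growth}
There is an integer $D$ such that $b(2^Dn)\ge2b(n)$ for all dyadic $n$. Consequently, for some $\chi>0$,
\[
b(n')\le C(n'/n)^\chi b(n)\quad(n'\le n),\qquad b(n)\ge cn^\chi,\qquad b^*(n)\le Cb(n).
\]
\end{proposition}

Here is the idea. If $b$ is nearly constant over many scales, then $S$ is essentially a bounded function, so it is nearly flat at most places and scales. Interpolating with a rare large gain creates a small upward step in $S$ at a prescribed time, at a small cost in probability. But a bounded function has room for very few isolated steps.

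\begin{proof}
Take a large $L_0$ from Lemma~\ref{lem:price} and let $D=\lceil4\log_2L_0\rceil$. All estimates below hold for large $D$, with constants independent of $D$. Suppose that $n$ is the smallest dyadic counterexample, and put
\[
b=b(n),\qquad h=\log(2^Dn),\qquad\bar b=b+h.
\]
Then $b(2^Dn)\le2b$. By minimality, $b(n2^{-iD})\le2^{-i}b$ whenever $n2^{-iD}\ge1$, so $h\le CD\log(2b)$. Minimality also gives $b^*(n')\le CD^2b(n')$ for dyadic $n'\le2^Dn$.

\medskip\noindent\textbf{Step 1: A large gain.}
There are $m\le2^{D/4}n$ and $s\le D^{-\gamma/2}$ such that
\begin{equation}\label{pars}
\log\E e^{sF_m}\ge1,\qquad s\bar b\ge1,\qquad sb\le D^{1.3},\qquad sh\le D^{1-\gamma/2}.
\end{equation}
If $b\le D^{1.3}$, take $m=L_0$ and $s=(\log L_0)^{-\gamma}$. Otherwise, take a record $m\le n$ with $b(m)=b$, and let $n'=1\vee n2^{-D\lceil3\log_2D\rceil}$. Then $b^*(n')+\log m\le c_1b$. Also $3n'\le m$, because $b(3n')<b$. So Lemma~\ref{lem:frac}(ii) gives \eqref{pars} with $s=CD\log D/b$.

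Put $\ell=D^{13}m$ and $G=D^{10}\bar b$. Superadditivity and Lemma~\ref{lem:extract}(ii) give
\begin{equation}\label{boost}
\Pp(F_\ell\ge G)\ge e^{-2sG},\qquad sG\le D^{12}.
\end{equation}

\medskip\noindent\textbf{Step 2: A convex measure of flatness.}
Let $K=D^{50}$, $J=\lfloor D/(200\log_2D)\rfloor$ and $L=3K^J\ell\le2^Dn$. Consider the polymer from $(0,0)$ to $(L,0)$. For $0\le i<K^J$ put $t_i=(K^J+i)\ell$ and $\sigma_i=S_{t_i}$.

We have $S_k\le U_k+C$ and $S_k=\Ll(0,0;L,0)+\log q_k-\Ll(k,X_k;L,0)$. The last $\Ll$ is at most $C$ plus a copy of $U_{L-k}$. By Lemma~\ref{lem:tails},
\begin{equation}\label{qtail}
\Pp(q_k<e^{-u})\le e^{-u}(CuL)^d+Ce^{-cu}\le Ce^{-cu}\qquad\text{for }u\ge Ch.
\end{equation}
Hence $\|\sigma_i\|\le C\bar b$.

Arrange the indices in the $K$-ary tree of intervals of lengths $K^j$, $0\le j\le J$. An interval is \emph{inner} if it is neither the first nor the last child of its parent. For inner $I$, let $\Phi(I)$ be the average of $\sigma$ over the right neighbor of $I$ minus its average over the left neighbor. Let $I_j(i)$ be the interval of length $K^j$ containing $i$. Call $i$ inner if $I_j(i)$ is inner for all $j<J$. At least half of the indices are inner. For these, define
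\[
\Psi_i(y)=\sum_{j<J}\Bigl[\bigl(y-\Phi(I_j(i))\bigr)^++\frac1{K-2}\sum_I\Phi(I)^-\Bigr],
\]
where $I$ runs over the inner children of $I_{j+1}(i)$. This is a convex function of $(y,\sigma)$, and it is nonincreasing in the increments of $\sigma$.

The averages of $\sigma$ along the tree form a martingale in a uniformly chosen index, and each $\Phi(I)$ is a difference of two values of its increments. By orthogonality and Cauchy--Schwarz, the average of $\E\Psi_i(0)$ over inner $i$ is at most $C\bar b\sqrt J$. So, for at least half of the inner $i$,
\begin{equation}\label{typical}
\Pp\bigl(\Psi_i(0)\le C\bar b\sqrt J\bigr)\ge\tfrac12.
\end{equation}

\medskip\noindent\textbf{Step 3: A large step.}
We show that every inner $i$ satisfies
\begin{equation}\label{bigstep}
\Pp\bigl(\Psi_i(G/2)\le JG/1000\bigr)\ge\tfrac18e^{-2sG}.
\end{equation}
Let $t=t_i$ and $M=D^4\bar b$. Let $\mathcal W$ be the ball of radius $D^{20}\sqrt{Lb}$. Consider the event that $|F(k,x;k',x')|\le M$ whenever $x,x'\in\mathcal W$ and $k<k'$ are multiples of $\ell$, both in $[0,t]$ or both in $[t+\ell,L]$. Cover $\mathcal W$ by cubes with $\rho=\sqrt{\ell b}$, and use Lemma~\ref{lem:chain}(ii) with a dyadic number comparable to $\ell$. There are at most $e^{CD}$ suprema, each of norm at most $CD^2\bar b$. So this event has probability at least $\frac12$. It is independent of $\{F(t,0;t+\ell,0)\ge G\}$, and we work on the intersection of the two.

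By Lemma~\ref{lem:tails}, the probability that $X_k\notin\mathcal W$ for some $k\in\ell\Z$ is at most $e^{-cD^{20}}$. This is negligible compared with \eqref{boost}, so we discard such paths.

Let $k<k'\le t$ be among the times $t_0,t_1,\dots$. Given $X_t$, the law of $(X_k,X_{k'})$ in $\mathcal W^2$ has density at most $e^{4M}$ with respect to a Brownian bridge. The same holds to the right of $t+\ell$. A union bound therefore shows that, outside a set of $\Pq$-probability $\frac12$,
\[
q_k\ge e^{-M},\qquad\frac{|X_{k'}-X_k|^2}{k'-k}\le CM+C(k'-k)D^{40}b/L\le CM.
\]
The first bound holds for every $k\in\{t_0,t_1,\dots\}$. The second holds for all pairs of these times on the same side of $[t,t+\ell]$ with $k'-k\le L/K$.

For such pairs, \eqref{tri} gives $S_{k'}-S_k\ge\Ll(k,X_k;k',X_{k'})-C\ge-CM$. It also gives $\Ll(0,0;L,0)\ge G-CM$. So, for $k\le t<k'$,
\[
S_{k'}-S_k=\Ll(0,0;L,0)+\log q_{k'}-\Ll(k',X_{k'};L,0)-S_k\ge G-CM\ge G/2.
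\]
Thus $\Phi(I_j(i))\ge G/2$ for all $j$, and $\Phi(I)\ge-CM$ for all $I$. This proves \eqref{bigstep}.

\medskip\noindent\textbf{Step 4: A small step is likely.}
Let $y=D^{\gamma/10}(h+bD^{-0.4})$, so that $sy\le D^{1-\gamma/3}$ by \eqref{pars}. Apply Lemma~\ref{lem:PL}(ii) to \eqref{typical} and \eqref{bigstep}, with $w=2y/G$ and $a=Ch$. By \eqref{qtail}, the error terms total at most $e^{-D}$. Moreover,
\[
C\bar b\sqrt J+wJG/1000+2J(2a+C)\le Jy/100.
\]
The convexity of $\Psi_i$ now gives, for at least half of the inner $i$,
\begin{equation}\label{likely}
\Pp\bigl(\Psi_i(y)\le Jy/100\bigr)\ge\exp(-5D^{1-\gamma/3}).
\end{equation}

\medskip\noindent\textbf{Step 5: Small steps are sparse.}
Outside an event of probability $e^{-D}$ we have $\max|\sigma|\le D^2\bar b$. Fix such a $\sigma$. Call an interval \emph{calm} if $\Phi^-$ averages at most $y/20$ over its inner children. The sum of $\Phi$ over these children telescopes, and is at most $4D^2\bar b$. So, in a calm interval, $\Phi^+$ averages at most $y/16$, and at most one eighth of the inner children have $\Phi\ge y/2$.

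If $\Psi_i(y)\le Jy/100$, then at $4J/5$ or more of the levels, $I_{j+1}(i)$ is calm and $\Phi(I_j(i))\ge y/2$. Choose an inner $i$ uniformly by descending the tree. The probability of this event is then at most $2^J8^{-4J/5}\le2^{-J}$. So the average over inner $i$ of the left side of \eqref{likely} is at most $2^{-J}+e^{-D}$. Since $J\ge cD/\log D$, this contradicts \eqref{likely}.
\end{proof}

\section{One solution for each direction}\label{sec:Buse}
Call $n$ \emph{good} if it is a record and $b(t)\le(t/n)^{3/4}b(n)$ for all $t\ge n$. There are arbitrarily large good $n$. Indeed, $b$ is unbounded, so there are large records $n_0$. A maximizer of $t^{-3/4}\E F_t^-$ over $t\ge n_0$ exists by Lemma~\ref{lem:frac}(i), and it is good.

Let $\beta\ge b(m)$. Proposition~\ref{prop:growth}, Lemma~\ref{lem:chain}(ii) with $\rho=\sqrt{m\beta}$, and a union bound over pairs of cubes give
\begin{equation}\label{global}
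|F(k,x;k+m,y)|\le\beta\Bigl[\Xi+C\log\Bigl(2+\frac{|x|+|y|}{\sqrt{m\beta}}\Bigr)\Bigr]\quad\text{for all }x,y.
\end{equation}
For $m\le2$, use semiconvexity in place of Lemma~\ref{lem:chain}. Here and below, $\Xi$ denotes a variable with $\Xi\ge1$ and $\|\Xi\|\le C$, determined by the kicks in the time interval concerned. We also have $|V_k(x)|\le C_V\log(2+|k|+|x|)$.

\subsection{Directions and the regularity of profiles}
For a polymer started at $(0,x)$, write $v_t=(X_t-x)/t$. Let $t<t'\le2t$ be integers and let $\beta\ge b(2t)$. Given $X_{t'}=y$, the law of $X_t$ has density
\[
\exp\bigl(F(0,x;t,\cdot)+F(t,\cdot\,;t',y)-F(0,x;t',y)\bigr)
\]
with respect to a Gaussian of mean $\bar z=x+tv_{t'}$ and variance at most $t/2$ per coordinate. Insert \eqref{global}, and bound the dependence on $X_t$ by $C\sqrt{\beta/t}\,|X_t-\bar z|$. Gaussian integration gives
\begin{equation}\label{bend}
\log\Eq\bigl[e^{t|v_t-v_{t'}|^2/4}\bigm|X_{t'}\bigr]\le C\beta\Bigl[\Xi_{t,t'}+\log\frac t{t'-t}+\log\Bigl(2+\frac{|x|+t|v_{t'}|}{\sqrt{t\beta}}\Bigr)\Bigr].
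\end{equation}

\begin{lemma}\label{lem:dir}
Almost surely, the following hold for all starting points.

\textup{(i)} For the polymer of any solution, $X_t/t$ converges $\Pq$-a.s.\ to a limit $\Theta\in\R^d$.

\textup{(ii)} For polymers ending at $(N,z)$ with $z/N$ bounded, the mean length of the first unit step is bounded.
\end{lemma}
\begin{proof}
We may start at time $0$. By Lemma~\ref{lem:frac}(i) and the Borel--Cantelli lemma, the right side of \eqref{bend} is at most $C_Vt^{3/5}\log(2+|x|+|v_{t'}|)$. Therefore
\begin{equation}\label{crude}
|v_t-v_{t'}|\le C_Vt^{-1/5}\sqrt{\log(2+|x|+|v_{t'}|)}
\end{equation}
holds in conditional mean, and also outside a conditional probability $e^{-\sqrt t}$. For an infinite polymer, it thus holds for all large $t$ and all $t'\in(t,2t]$. Along dyadic times, $1+|v_t|$ changes by factors $1+O(t^{-1/5})$. So $v_t$ is bounded, and then Cauchy. Given $X_k$ and $X_{k+1}$, the point $X_{k+1/2}$ is Gaussian reweighted by $e^{V_k}$, so the limit extends to half-integer times. For (ii), iterate the mean form of \eqref{crude} along $1,2,4,\dots,N$.
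\end{proof}

\begin{lemma}\label{lem:env}
Suppose that $b(t)\le(t/n)^{3/4}b$ for all $t\ge n$. There is a function $A$ of $(V_k)_{k\ge0}$ with $\|A\|\le C$ such that, almost surely, for all $x$,
\[
\limsup_{N\to\infty,\ z/N\to0}|\Ll(0,x;N,z)-\Ll(0,0;N,z)|\le Ab+\frac{|x|^2}{4n}.
\]
\end{lemma}
\begin{proof}
Let $r=\sqrt{nb}$ and $t_j=2^{j+2}n$, and choose $J$ with $t_J<N\le2t_J$. For the polymer from $(0,x)$ to $(N,z)$, put $\alpha_j=(n/r)\Eq|v_{t_j}|$ and $\alpha=\max_{j\le J}\alpha_j$. By \eqref{crude}, $\alpha_J\to0$. Jensen's inequality and \eqref{bend}, with $\beta=C2^{3j/4}b$, give
\[
\alpha_j\le\alpha_{j+1}+C2^{-j/8}\bigl[\Xi_j+j+\log(2+|x|/r)+\log(2+\alpha)\bigr]^{1/2}.
\]
Summing over $j$ shows that, eventually, $\alpha^2\le C[\sum_j2^{-j/8}\Xi_j+\log(2+|x|/r)]$.

Decompose at time $t_0$ and apply Jensen's inequality. Together with \eqref{global}, this gives
\begin{align*}
\Ll(0,x;N,z)-\Ll(0,0;N,z)&\le\Eq\bigl[\Ll(0,x;t_0,X_{t_0})-\Ll(0,0;t_0,X_{t_0})\bigr]\\
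&\le\frac{|x|^2}{8n}+\frac{\alpha r|x|}n+Cb\bigl[\Xi+\log(2+\alpha+|x|/r)\bigr].
\end{align*}
Young's inequality gives the upper bound. The lower bound is the same, using the polymer from $(0,0)$.
\end{proof}

\subsection{Forcing two polymers to meet}
Let $n$ be good, $b=b(n)$ and $r=\sqrt{nb}$. Define $\Gamma=\sup\{F(0,0;n,y):y\in[-r,r]^d\}$, so that $\|\Gamma\|\le Cb$. For two paths, put $O=\sum_{j<n}R(X_{j+1/2}-X'_{j+1/2})$. With $X,X'$ independent Brownian motions from $0$, let
\[
H(X)=\sum_{j<n}V_j(X_{j+1/2})-\lambda n+\frac{|X_n|^2}{4n},\qquad Z^+=Ee^{H(X)},\qquad Z^{(2)}=Ee^{H(X)+H(X')-O}.
\]

\begin{lemma}\label{lem:meet}
For every $A$ there is $c_A>0$ such that $\Pp(Z^{(2)}\le e^{2\Gamma-Ab})\ge c_A$ for all large good $n$.
\end{lemma}
\begin{proof}
Let $s=\kappa/b$, where $\kappa$ is large and fixed. For large $n$ we have $s<1$. Because $R\ge0$, the covariance of $H(X)+H(X')$ dominates the one obtained by giving $X'$ independent kicks. Half the difference of the two variances is exactly $O$. So (G4) gives $\E(Z^{(2)})^s\le(\E(Z^+)^s)^2$. Splitting according to the cube containing the endpoint gives $Z^+\le e^{Cb}\sum_{z\in\Z^d}e^{\Gamma_z-c|z|^2b}$, where each $\Gamma_z$ is a copy of $\Gamma$. Hence
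\begin{equation}\label{BK}
\E(Z^{(2)})^s\le e^{C\kappa}(\E e^{s\Gamma})^2.
\end{equation}

By (G3), $\phi(s)=s^{-1}\log\E e^{s\Gamma}$ is convex, and $\phi(0)\le Cb$. By Proposition~\ref{prop:growth}, Lemma~\ref{lem:frac}(ii) applies to the record $n$ with a bounded ratio of the two lengths. So $\phi(s)\ge\phi_n(s)\ge c\kappa b$. It follows that $\phi(2s)-\phi(s)\ge(c\kappa-C)b$, that is,
\[
\E e^{2s\Gamma}\ge e^{2\kappa(c\kappa-C)}(\E e^{s\Gamma})^2.
\]
Comparing with \eqref{BK}, we can fix $\kappa=\kappa(A)$ so that $\E(e^{Ab}Z^{(2)})^s\le\frac12\E e^{2s\Gamma}$. The event in the lemma then carries at least half of $\E e^{2s\Gamma}$, which is at least $1$. By Cauchy--Schwarz, it remains to bound $\E e^{4s\Gamma}$ uniformly in $n$.

Let $\beta=cb/\kappa$ with $c$ small. By Proposition~\ref{prop:growth}, we can split $[0,n]$ into $K=K(\kappa)$ comparable intervals whose lengths $m$ satisfy $b(m)\le\beta$. Apply \eqref{global} on each interval, bound the logarithms by linear functions, and integrate over the Brownian bridge. This gives $\Gamma\le\beta\sum_{i\le K}\Xi_i+C_\kappa b$ with independent $\Xi_i$. Since $4s\beta=4c$ is small, the bound follows.
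\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Buse}]
By shear invariance we may take $\theta=0$. Consider any sequence with $N\to\infty$ and $z/N\to0$. By Lemma~\ref{lem:env} and semiconvexity, it has a subsequence along which $\pi[\Ll(k,\cdot\,;N,z)]$ converges locally uniformly for every $k\ge0$. By Lemma~\ref{lem:dir}(ii), the limit is a solution. Let $\mathcal B$ be the set of all solutions obtained in this way.

We first bound the steps of their polymers. Apply Lemma~\ref{lem:env} with $n=4$ and $b=C$, centered at each point of the space-time lattice. The Borel--Cantelli lemma gives, for all $u\in\mathcal B$,
\[
|u_k(y)-u_k(x)|\le C_V\log(2+k+|x|)+|y-x|^2/8.
\]
So, with $\Pq$-probability at least $1-1/n$, the polymer of $u$ from $(0,0)$ has all its half-steps up to time $n$ shorter than $C_V\sqrt{\log n}$.

Now let $n$ be good. Lemma~\ref{lem:env}, applied from time $n$, gives an event of probability at least $\frac12$ on which $|u_n(y)|\le Cb+|y|^2/(4n)$ for all $u\in\mathcal B$ and all $y$. This event is independent of the one in Lemma~\ref{lem:meet}. Suppose both occur, with $A$ a large constant. By semiconvexity, $\int e^{\Ll(0,0;n,y)+u_n(y)}dy\ge e^{\Gamma-Cb}$. Hence independent polymers $X,X'$ from $(0,0)$ of any $u,u'\in\mathcal B$ satisfy
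\begin{equation}\label{overlap}
\Eq e^{-O}\le e^{Cb-2\Gamma}Z^{(2)}\le e^{-b}.
\end{equation}

Put $Y=X-X'$ and $\rho_k=1\wedge\exp(-2Y_{k+1/2}\cdot Y_{k+1})$ for $1\le k<n$. Write
\[
1=\sum_k\rho_k\prod_{j<k}(1-\rho_j)+\prod_k(1-\rho_k).
\]
The law of $(X,X')$, weighted by the $k$th term of the sum, is invariant under exchanging the two paths up to time $k+\frac12$. Indeed, $\rho_k$ replaces the product of the next two heat kernels by the minimum of that product and its exchanged version. So the total variation distance between the laws of $X_1$ and $X_1'$ is at most $\Eq\exp(-\sum_k\rho_k)$.

By \eqref{overlap}, with $\Pq$-probability at least $1-e^{-b/2}$ there are at least $cb$ indices $k$ with $|Y_{k+1/2}|\le r_0$. By the step bound, each of these has $\rho_k\ge e^{-C_V\sqrt{\log n}}$. Since $b\ge cn^\chi$, the bound on the distance tends to $0$ as $n\to\infty$. By Fatou's lemma, with positive probability both events occur for infinitely many good $n$. In that case $X_1$ and $X'_1$ have the same law, so $u_1=u_1'$ for all $u,u'\in\mathcal B$.

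Let $\mathsf U_k$ be the event that $\pi[\Ll(k,\cdot\,;N,z)]$ converges as $N\to\infty$ and $z/N\to0$. We have shown that $\Pp(\mathsf U_1)>0$. The events $\mathsf U_k$ have equal probabilities, $\mathsf U_{k+1}\subset\mathsf U_k$ almost surely, and $\mathsf U_k$ depends only on $(V_j)_{j\ge k}$. By Kolmogorov's zero--one law, they all have probability $1$. Thus $\mathcal B$ consists of a single solution. It is stationary, and $u_1$ is independent of $V_0$, so the law of $W^0=u_0$ is invariant.

Finally, apply Lemma~\ref{lem:env} with $b=Cn^{3/4}$ for every $n$. This gives $|W^0(x)|\le C_Vn^{3/4}\log(2n)+|x|^2/(4n)$. Taking $n=\lceil|x|^{8/7}\rceil$ shows that $W^0(x)=o(|x|)$.
\end{proof}

\section{Characterizing the extremal invariant measures}\label{sec:class}
\subsection{No polymer is straight}
A stationary solution may select very atypical endpoints for its polymer. We therefore need a lower bound on bending that holds for all endpoints at once. It comes from the following estimate of the mean loss along a straight line.

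\begin{lemma}\label{lem:mean}
For all large records $m$, we have $\E F_m\le-b(m)/\log^6m$.
\end{lemma}
\begin{proof}
Suppose not, and let $b=b(m)$. Then $\E F_m^+\ge b/2$ and $\E F_m^-=b$. By Lemma~\ref{lem:tails}, both $\{F_m\ge b/4\}$ and $\{F_m\le-b/2\}$ have probability at least $c$.

Let $w=\sqrt{mb}\log^2m$. By the same lemma, with probability tending to $1$, restricting to paths within $w$ of the axis changes $F_m$ by at most $1$. For $|z|=3w$, the restricted free energies along the axis and along its translate by $z$ are independent. So the centered variable $Y=F(0,0;m,0)-F(0,z;m,z)$ has $\E|Y|\ge cb$.

Let $K=\lfloor\log^{10}m\rfloor$. Bound $F_{(K+2)m}$ below by \eqref{tri}, spending the middle $K$ blocks on the better of the two lines. With $Y_i$ independent copies of $Y$, this gives
\[
0\ge\E F_{(K+2)m}\ge K\E F_m+\tfrac12\E\Bigl|\sum_{i\le K}Y_i\Bigr|-Cb\log^4m-CK\log m.
\]
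By the Marcinkiewicz--Zygmund inequality, the second term is at least $c\sqrt K\,\E|Y|\ge cb\log^5m$. Since $b\ge cm^\chi$, the other terms total at least $-Cb\log^4m$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:notstraight}
There are sequences $\ell,K\to\infty$ such that, with $n=(K+1)\ell$, the following holds with probability tending to $1$. For all $|x|,|y|\le n^2$, the polymer from $(\ell,x)$ to $(n,y)$ has probability at most $1/n$ of lying within $K^3\sqrt\ell$ of its chord at all times in $\ell\Z$.
\end{proposition}
\begin{proof}
Let $m$ be large and good, $b=b(m)$, and $a=b/\log^6m$. Take a dyadic $n'$ within a factor of $2$ of $m(\log m)^{-7/\chi}$. Put $\ell=m-2n'$, $K=\lceil\log^{100}m\rceil$ and $\rho=2K^3\sqrt\ell$. By Proposition~\ref{prop:growth}, $\rho^2/n'+b^*(n')+\log m=o(a)$. So Lemmas~\ref{lem:chain} and~\ref{lem:mean} give $\E F_\ell^\square\le-a/2$ and $\|F_\ell^\square\|\le Cb$.

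For lattice points $x,y$, center cubes of radius $\rho$ on their chord at the times in $\ell\Z$. The suprema of $F$ between consecutive cubes are $K$ independent copies of $F_\ell^\square$. By Bernstein's inequality, their sum exceeds $-Ka/4$ with probability at most $\exp(-cK/\log^{12}m)$. This permits a union bound over the $Cn^{4d}$ relevant lattice pairs.

On the other hand, by \eqref{global} and because $m$ is good, with probability tending to $1$,
\[
F(\ell,x;n,y)\ge-CK^{3/4}b\log m\ge-Ka/8\qquad\text{for all }|x|,|y|\le n^2.
\]
A path as in the statement passes through the cubes attached to the nearest lattice pair. So its $\Pq$-probability is at most $e^{-Ka/4+Ka/8}\le1/n$.
\end{proof}

\subsection{Ruling out standing shocks}
\begin{proof}[Proof of Theorem~\ref{thm:noshock}]
By Lemma~\ref{lem:dir}, the polymer has a direction $\Theta$. Its transition densities are strictly positive, so the $\Pq$-laws of $\Theta$ for different starting points are equivalent. Their common support is invariant under the time shift. By ergodicity, it is deterministic. Suppose that it contains two points. Then there are a unit vector $\mathrm e$ and a number $\vartheta$ such that, almost surely, both $\{\Theta\cdot\mathrm e>\vartheta\}$ and $\{\Theta\cdot\mathrm e<\vartheta\}$ have positive $\Pq$-probability.

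\medskip\noindent\textbf{Step 1: The free energy is concentrated.}
Start the polymer at $(0,0)$, and fix a small $\ve>0$. Choose $k$ and $A$ so that, with probability at least $1-\ve$, each of the two events
\[
\bigl\{\pm(X_t\cdot\mathrm e-\vartheta t)\ge r_0\text{ for all }t\ge k\bigr\}
\]
has $\Pq$-probability at least $e^{-A}$. Take $\ell,K,n$ from Proposition~\ref{prop:notstraight} with $\ell\ge k$, and let
\[
G=\log\int Z(0,0;n,y)e^{u_n(y)}\,dy.
\]
Define $G^\pm$ in the same way, restricting to paths that satisfy the corresponding constraint for $k\le t\le n$. With probability at least $1-\ve$, both $G^+$ and $G^-$ lie in $[G-A,G]$.

Recall that $u_n$ is independent of $V_0,\dots,V_{n-1}$. Let $\mathcal G=\sigma(u_n,V_0,\dots,V_{k-1})$. Given $\mathcal G$, the variables $G^+$ and $G^-$ use the kicks in half-spaces at distance $2r_0$ from each other. So they are conditionally independent. If $M$ is a conditional median of $G^-$, it follows that
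\[
\Pp(|G^+-M|>A)\le2\,\Pp(|G^+-G^-|>A)\le2\ve.
\]
Hence $\Pp(|G-M|>2A)\le3\ve$.

Let $v$ be any path vanishing on $[0,\ell]$ and at $n$. Given $\mathcal G$, the variable $G^v$ has the same law as $G$. So $\Pp(|G^v-G|>4A)\le6\ve$. By \eqref{shear} and Markov's inequality,
\begin{equation}\label{cold}
\Pp\bigl(\langle v,X\rangle>\Kin(v)+4A+\log(1/\ve)\bigr)\le7\ve.
\end{equation}

\medskip\noindent\textbf{Step 2: The polymer is straight.}
For $2\le i\le K$ let $\Delta_i=2X_{i\ell}-X_{(i-1)\ell}-X_{(i+1)\ell}$, and let $|\Delta|^2=\sum_i|\Delta_i|^2$. Take independent vectors $\omega_i$, uniform on $\{\pm1\}^d$ and independent of everything else. Put
\[
v_t=(K\ell)^{-1/2}\sum_{i=2}^K(\ell-|t-i\ell|)^+\,\omega_i.
\]
Then $\Kin(v)\le C$ and $\langle v,X\rangle=(K\ell)^{-1/2}\sum_i\omega_i\cdot\Delta_i$. By symmetry and the Paley--Zygmund inequality, given $X$, this sum is at least $|\Delta|/2$ with probability at least a universal $c_*>0$. Choose $\ve=c_*/14$. Then \eqref{cold} gives a constant $A'$, independent of $n$, with
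\[
\Pp\bigl(|\Delta|\le A'\sqrt{K\ell}\bigr)\ge\tfrac12.
\]
On this event, at the times in $\ell\Z$, the path lies within $K^2|\Delta|$ of its chord over $[\ell,n]$. For large $K$ this distance is at most $K^3\sqrt\ell$. Also $|X_\ell|,|X_n|\le n^2$ with probability tending to $1$, since $X_t/t$ converges. Given these two endpoints, the path between them is a point-to-point polymer. This contradicts Proposition~\ref{prop:notstraight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:Buse} provides the measures $\mu_\theta$. They have stationary increments because the construction of $W^\theta$ commutes with translations.

Let $\mu$ be extremal, let $(u_k)$ be its stationary solution, and let $\theta$ be given by Theorem~\ref{thm:noshock}. Write $\Pq_x$ for the polymer of $u$ from $(0,x)$, and let $E_N=\{|X_N/N-\theta|\le\ve\}$. Then
\[
e^{u_0(x)}\,\Pq_x(E_N)=\Eq_0\Bigl[\frac{Z(0,x;N,X_N)}{Z(0,0;N,X_N)};\,E_N\Bigr].
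\]
Both $\Pq_x(E_N)$ and $\Pq_0(E_N)$ tend to $1$. Since $\theta$ is deterministic, Theorem~\ref{thm:Buse} applies. Letting $N\to\infty$ and then $\ve\to0$ gives $u_0=W^\theta$ almost surely, so $\mu=\mu_\theta$.

By the ergodic decomposition, every invariant measure is therefore a mixture of the $\mu_\theta$. The mixing measure is the law of the asymptotic slope. So it is unique, and each $\mu_\theta$ is extremal.
\end{proof}

\appendix
\section{Gaussian inequalities}\label{app:Gauss}
\begin{itemize}
\item[(G1)] \emph{Pr\'ekopa--Leindler inequality} \cite{Pre,Bor}. Let $\nu$ be a Gaussian measure on a separable Fr\'echet space, or its product with a finite-dimensional Lebesgue measure. Suppose that $f,g,h\ge0$ are measurable and that $h((1-w)\zeta+w\zeta')\ge f(\zeta)^{1-w}g(\zeta')^w$ for all $\zeta,\zeta'$. Then $\int h\,d\nu\ge(\int f\,d\nu)^{1-w}(\int g\,d\nu)^w$. We apply this on the linear subspace of kicks with sublinear growth, which has full measure.

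\item[(G2)] \emph{Concentration.} The variable $F_n$ is $\sqrt{nR(0)}$-Lipschitz in the Cameron--Martin norm. Hence $\log\E e^{s(F_n-\E F_n)}\le s^2nR(0)/2$ for all $s\in\R$.

\item[(G3)] \emph{Convexity} \cite{Chen}. If $Y$ is a convex Lipschitz function of a Gaussian vector, then $s^{-1}\log\E e^{sY}$ is convex on $[0,\infty)$, with value $\E Y$ at $0$. Indeed, by the Bou\'e--Dupuis formula \cite{BD}, it equals
\[
\sup_u\E\Bigl[Y\Bigl(B_1+s\int_0^1u_t\,dt\Bigr)-\frac s2\int_0^1|u_t|^2\,dt\Bigr],
\]
where $B$ is a Brownian motion and $u$ is adapted. The statement extends to Gaussian fields by conditioning on finitely many coordinates.

\item[(G4)] \emph{Kahane's inequality} \cite{Kah}. Let $Y,Y'$ be centered continuous Gaussian fields on $\R^N$, with the covariance of $Y$ pointwise at least that of $Y'$. For a finite measure $\nu$ and $0<s\le1$,
\[
\E\Bigl(\int e^{Y-\E Y^2/2}\,d\nu\Bigr)^s\le\E\Bigl(\int e^{Y'-\E Y'^2/2}\,d\nu\Bigr)^s.
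\]
\end{itemize}

\section{Standing shocks for weak noise}\label{app:weak}
\begin{proof}[Proof of Proposition~\ref{prop:weak}]
We use the martingale of \cite{Bol}. Let $X$ be a Brownian motion with drift $\theta$ started from $(k,x)$, and set
\[
M_k^\theta(x)=\lim_{n\to\infty}E\exp\sum_{j=k}^{n-1}\bigl(V_j(X_{j+1/2})-R(0)/2\bigr).
\]
The second moments are at most $E\exp\sum_jR(X_{j+1/2}-X'_{j+1/2})$. For small noise this is finite, by transience and Khas'minskii's lemma. So the limit has mean $1$. Put $g_k^\theta(x)=e^{\theta\cdot x}M_k^\theta(x)$. Passing to the limit in the Markov property gives
\[
g_k^\theta(x)=e^{-(R(0)+|\theta|^2)/2}\int Z(k,x;k+1,y)\,g^\theta_{k+1}(y)\,dy.
\]
By semiconvexity, the right side is a continuous version of $g_k^\theta$. It is positive unless $g^\theta_j$ vanishes identically for all $j>k$, which the zero--one law excludes.

The constant in this linear equation is the same for $\theta$ and $-\theta$. So $\pi[\log(g_k^\theta+g_k^{-\theta})]$ is a stationary solution. The law of $M_0^{\pm\theta}(x)$ does not depend on $x$, which gives the stated limits.
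\end{proof}

\end{document}
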